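\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\lr}{\langle\,\cdot\,,\cdot\,\rangle}
\newcommand{\hm}{\widehat M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{Incomplete compact Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the signatures in which a compact Einstein manifold can be
geodesically incomplete: they are precisely the indefinite ones, in dimensions
$n\ge4$. Thus the completeness theorem of Carri\`ere and Klingler, on compact
Lorentzian manifolds of constant curvature, does not extend to Einstein metrics
in any dimension above three. Our non-Lorentzian examples are Ricci-flat,
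locally homogeneous torus bundles over the circle. The four-dimensional
Lorentzian one comes from a periodic solution of the Bianchi IX vacuum equations
with a cosmological constant. The same solution yields a Lorentzian Einstein
metric on $S^1\times S^3$.
\end{abstract}

\maketitle

\section*{Introduction}
A pseudo-Riemannian metric $g$ is called \emph{Einstein} if $\Ric=\kappa g$ for
a constant $\kappa$, and \emph{complete} if all its maximal geodesics are
defined on the whole line. On a compact manifold, definite metrics are complete,
while indefinite ones need not be.

Several curvature conditions restore completeness for compact Lorentzian
manifolds. This was proved for flat metrics by Carri\`ere \cite{carriere}, for
constant curvature by Klingler \cite{klingler}, and for all locally symmetric
metrics by Allout and Hanounah \cite{allout-hanounah}. It also holds for
pp-waves \cite{leistner-schliebner} and, more generally, in the presence of a
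null parallel vector field \cite{mehidi-zeghib}. In the signature $(2,2)$,
compact flat manifolds of Kleinian type are complete
\cite{diaf-galiay-hanounah}.

Einstein metrics in dimensions $n\le3$ have constant curvature, and so they are
complete on compact manifolds. This leads to a natural question: is every
compact Einstein manifold complete? The case of main interest is the Lorentzian
one with $n=4$, where one asks whether a compact vacuum spacetime, with a
cosmological constant allowed, can be singular.

We show that the answer is negative \emph{in every indefinite signature, in
every dimension $n\ge4$} (Theorem~\ref{main}).

Indefinite Einstein metrics are known to exist on various nilpotent groups of
higher dimensions \cite{conti-rossi,boucetta-tibssirte}. We have not seen the
above question settled in the literature, and we know of no earlier compact
Lorentzian Einstein four-manifold with $\kappa\ne0$, complete or not.

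Our non-Lorentzian examples adapt the construction, by Derdzinski and Terek
\cite{derdzinski-terek}, of incomplete compact manifolds with parallel Weyl
tensor, which builds on \cite{derdzinski-roter}. They take a plane wave having
an isometry that stretches the affine parameter of a null geodesic by a factor
$q$, with $q+q^{-1}\in\Z$. This isometry acts on the solution space of a linear
differential equation. They select half of an eigenbasis so that the resulting
exponents of $q$, together with $-1$, are symmetric about $0$. The symmetry
provides an invariant lattice, and hence a compact quotient. None of their
metrics is Einstein. In Sections~\ref{dm}--\ref{nl} we let the nilpotent part of
the wave vary, and relax the selection rule. This gives Ricci-flat examples in
all indefinite signatures other than the Lorentzian ones (Theorem~\ref{rflat}).

The same scheme cannot produce a Lorentzian Einstein metric
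(Remark~\ref{nolor}). In that signature we use
fibres which are quotients of $\SL$ rather than tori
(Section~\ref{sf}). When $n=5$, a nilpotent self-adjoint endomorphism again
reduces the Einstein condition to linear equations, solved in Appendix~A. When
$n=4$ a different ingredient is needed: a periodic solution of a nonlinear
system. We obtain it in Theorem~\ref{perio} by a shooting argument. Its
application to $S^1\times S^3$ does not concern completeness, and is described
in Appendix~B.

Our incomplete Lorentzian examples all have $\kappa<0$, in the sign convention
$(-+\dots+)$. Whether a compact \emph{Ricci-flat} Lorentzian four-manifold can be
incomplete is not decided here.

\section{Preliminaries}\label{pr}
Manifolds are connected and have no boundary. The first lemma is the arithmetic
observation underlying \cite{derdzinski-terek}.

\begin{lemma}\label{latti}
Let $q>1$ and $q+q^{-1}\in\Z$. If $Y\subseteq\Z$ is finite and $Y=-Y$, the
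diagonal endomorphism of $\R^Y$ with the entries $q^a$, $a\in Y$, maps some
lattice onto itself.
\end{lemma}
\begin{proof}
The numbers $c_a=q^a+q^{-a}$ are integers, since $c_{a+1}=c_1c_a-c_{a-1}$. For
$a>0$ the matrix $\mathrm{diag}(q^a,q^{-a})$ is conjugate to the companion
matrix of $x^2-c_ax+1$, which lies in $\mathrm{SL}(2,\Z)$. We take the direct
sum of the resulting lattices, adding a summand $\Z$ if $0\in Y$.
\end{proof}

\begin{lemma}\label{squar}
Let $\mathcal P,\mathcal N,\mathcal U,\mathcal V$ be relatively open subsets of
a closed convex quadrilateral $K$, with
$\mathcal P\cap\mathcal N=\mathcal U\cap\mathcal V=\varnothing$. If they are
disjoint from its bottom, top, left and right side, respectively, then they do
not cover $K$.
\end{lemma}
\begin{proof}
The function
$\mathrm{dist}(\,\cdot\,,K\smallsetminus\mathcal P)
-\mathrm{dist}(\,\cdot\,,K\smallsetminus\mathcal N)$
is nonpositive on the bottom side, nonnegative on the top side, and nonzero on
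$\mathcal P\cup\mathcal N$. Define a second function in the same way from
$\mathcal U$ and $\mathcal V$. By the Poincar\'e--Miranda theorem \cite{kulpa},
the two have a common zero.
\end{proof}

\begin{remark}\label{inequ}
The logarithmic mean $\ell(a,b)=\int_0^1a^sb^{1-s}\,ds$ of $a,b>0$ is smooth and
increasing in each variable, with $\ell(a,b)\ge\sqrt{ab}$ and
$b-a=\ell(a,b)\log(b/a)$. Also, for $a,b,c>0$,
\begin{equation}\label{sch}
a^2+b^2+c^2-2(ab+bc+ca)\ \ge\ -3(abc)^{2/3}.
\end{equation}
To see this, apply Schur's inequality $x^3+y^3+z^3+3xyz\ge\sum xy(x+y)$ to
$(x,y,z)=(a^{2/3},b^{2/3},c^{2/3})$, and use $x+y\ge2\sqrt{xy}$.
\end{remark}

\begin{remark}\label{inher}
Completeness is unaffected by isometric coverings and by a change of sign of the
metric. A product with an incomplete factor is incomplete.
\end{remark}

\section{Dilational models and selectors}\label{dm}
Fix $q$ as in Lemma~\ref{latti}, an $m$-dimensional pseudo-Euclidean space
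$(V,\lr)$, a linear isometry $C$ of $V$, and a smooth curve $A(t)$, $t>0$, of
self-adjoint endomorphisms of $V$ such that
\begin{equation}\label{cac}
CA(t)C^{-1}=q^2A(qt)\quad\text{for all }t>0.
\end{equation}
The associated \emph{dilational model} is the plane wave
\begin{equation}\label{met}
\hm=(0,\infty)\times\R\times V,\qquad
g=\langle A(t)v,v\rangle\,dt^2+dt\,ds+\langle dv,dv\rangle,
\end{equation}
points of $\hm$ being written as $(t,s,v)$. As for any plane wave,
\begin{equation}\label{ric}
\Ric=-\tr A(t)\,dt^2.
\end{equation}
The models of \cite{derdzinski-terek} are those in which $A(t)$ has a constant
nonzero traceless part and a nonconstant trace.

Let $\mathcal E$ be the $2m$-dimensional space of solutions
$u:(0,\infty)\to V$ of $\ddot u=Au$. It carries the skew form
$\varOmega(u,w)=\langle\dot u,w\rangle-\langle u,\dot w\rangle$, the right-hand
side being constant in $t$. By \eqref{cac}, the formula
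$(\varPi u)(t)=Cu(t/q)$ defines an operator $\varPi:\mathcal E\to\mathcal E$,
and
\begin{equation}\label{pio}
\varOmega(\varPi u,\varPi w)=q^{-1}\varOmega(u,w).
\end{equation}
Suppose that $\mathcal E$ has a basis $u_1,\dots,u_{2m}$ with
$\varPi u_i=q^{E(i)}u_i$ for distinct integers $E(i)$. We call an $m$-element
set $S\subseteq\{1,\dots,2m\}$ a \emph{balanced selector} if
\begin{enumerate}
\item[(a)] $E(i)+E(j)\ne-1$ whenever $i,j\in S$,
\item[(b)] $-1\notin E(S)$, and $Y=\{-1\}\cup E(S)$ satisfies $Y=-Y$,
\item[(c)] the vectors $u_i(t)$, $i\in S$, form a basis of $V$ for every $t>0$.
\end{enumerate}
The next lemma adapts \cite[Sections 4--5]{derdzinski-terek} to these models.

\begin{lemma}\label{quoti}
A dilational model with a balanced selector isometrically covers an incomplete
compact manifold, which is a torus bundle over the circle.
\end{lemma}
\begin{proof}
By (a) and \eqref{pio}, $\varOmega(u_i,u_j)=0$ for $i,j\in S$. Given
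$y\in\R^S$, set $u=\sum_{i\in S}y_iu_i$. Due to (c), the assignment
\[
(t,z,y)\longmapsto(t,\;z-\langle\dot u(t),u(t)\rangle,\;u(t))
\]
is a diffeomorphism $(0,\infty)\times\R\times\R^S\to\hm$. In the pullback of
\eqref{met}, the coefficient of $dt^2$ equals $\langle Au-\ddot u,u\rangle=0$,
and that of $dt\,dy_i$ equals $\varOmega(u,u_i)=0$. Thus
\begin{equation}\label{ros}
g=dt\,dz+\sum_{i,j\in S}\langle u_i(t),u_j(t)\rangle\,dy_i\,dy_j.
\end{equation}
All translations of the variables $(z,y)$ are isometries. Since
$u_i(qt)=q^{-E(i)}Cu_i(t)$, so is
\begin{equation}\label{dil}
(t,z,(y_i))\longmapsto(qt,\;q^{-1}z,\;(q^{E(i)}y_i)).
\end{equation}
By (b) and Lemma~\ref{latti}, the action of \eqref{dil} on $(z,y)$ preserves a
lattice. Dividing by this lattice, we get $(0,\infty)\times T^{m+1}$, with an
isometry induced by \eqref{dil}. That isometry multiplies $t$ by $q$, and so the
quotient by its powers is a compact manifold, the mapping torus of an
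automorphism of $T^{m+1}$.

Finally, the components of $g(\partial_t,\,\cdot\,)$ in \eqref{ros} are
constant, so that the $t$-coordinate lines are affinely parametrized geodesics.
They have no limits in $\hm$ as $t\to0$. Now Remark~\ref{inher} applies.
\end{proof}

\section{The non-Lorentzian case}\label{nl}
\begin{theorem}\label{rflat}
For any $n_-,n_+\ge2$, some torus bundle over the circle carries an incomplete,
locally homogeneous, Ricci-flat metric of signature $(n_-,n_+)$.
\end{theorem}
\begin{proof}
Let $V$ have a basis of null vectors $e_1,e_2$ with $\langle e_1,e_2\rangle=1$,
and set
\[
A(t)e_1=0,\quad A(t)e_2=6t^{-4}e_1,\qquad Ce_1=q^{-1}e_1,\quad Ce_2=qe_2.
\]
Then \eqref{cac} holds, the metric \eqref{met} has the signature $(2,2)$, and
$\Ric=0$ by \eqref{ric}. The solutions
\[
u_1=e_1,\qquad u_2=te_1,\qquad u_3=t^{-2}e_1+e_2,\qquad u_4=3t^{-1}e_1+te_2
\]
are eigenvectors of $\varPi$, with the exponents $-1,-2,1,0$. The set
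$S=\{3,4\}$ clearly satisfies (a) and (b), with $Y=\{-1,0,1\}$, while (c)
follows as $u_3\wedge u_4=-2t^{-1}e_1\wedge e_2$. Lemma~\ref{quoti} thus gives
an incomplete compact quotient. Explicitly, \eqref{ros} reads
\[
g=dt\,dz+2t^{-2}dy_3^2+8t^{-1}dy_3\,dy_4+6\,dy_4^2.
\]
This metric is invariant under \eqref{dil} with $q$ replaced by any positive
number, and hence homogeneous. For the other signatures we take products with
flat tori.
\end{proof}

The selectors of \cite{derdzinski-terek} contain exactly one index from each
pair $\{2j-1,2j\}$. That rule ensures (c), but forces $m$ to be odd. Our set
$\{3,4\}$ does not obey it.

\begin{remark}\label{nolor}
If $\lr$ is definite and $\tr A=0$, no balanced selector exists. Otherwise, let
$X(t)$ be the matrix with the columns $u_i(t)$, $i\in S$. Then $B=\dot XX^{-1}$
is self-adjoint, by (a), and $\dot B+B^2=A$. Hence $w=|\det X|^{1/m}$ satisfies
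$m\ddot w/w=(\tr B)^2/m-\tr B^2\le0$. However, (b) gives $\sum_{i\in S}E(i)=1$,
so that $w(t/q)=q^{1/m}w(t)$. Thus $w$ is not bounded above near $0$, which
contradicts its concavity.
\end{remark}

\section{Models with simple fibres}\label{sf}
Let $G$ be $\SL$ or $\mathrm{SU}(2)$. Its Lie algebra $\mathfrak g$ carries the
invariant inner product $\langle u,v\rangle=\frac12\tr uv$. This product has the
sign pattern $(-++)$ in the first case, and is minus the unit sphere metric in
the second. An invertible self-adjoint endomorphism $P$ of $\mathfrak g$ defines
a left-invariant metric $\langle P\,\cdot\,,\cdot\,\rangle$ on $G$, the Ricci
endomorphism of which is
\begin{equation}\label{rho}
\rho(P)=\frac{2}{\det P}\,\bigl(\tr P^2-2P^2\bigr)-4P^{-1}.
\end{equation}
For $P=\mathrm{diag}(a_1,a_2,a_3)$ this says that $\rho(P)$ is diagonal, with
the entries
\begin{equation}\label{rhd}
2\,[(a_j-a_k)^2-a_i^2]/(a_1a_2a_3),\qquad\{i,j,k\}=\{1,2,3\}.
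\end{equation}
When $G=\mathrm{SU}(2)$ and $a_i>0$, formula \eqref{rhd} is Milnor's
\cite[Theorem 4.3]{milnor}, with the sign of the metric reversed. The general
case follows, since both sides of \eqref{rho} are rational functions of a
self-adjoint endomorphism of $\mathfrak{sl}(2,\mathbb C)$.

Now let $P$ depend smoothly on a point of a Riemannian manifold
$(\Sigma,\gamma)$, \emph{with mutually commuting values}. On $\Sigma\times G$ we
consider the metric
\begin{equation}\label{fib}
g=\gamma+\langle P\,\cdot\,,\cdot\,\rangle,
\end{equation}
and we set $L=\frac12P^{-1}dP$, an endomorphism-valued $1$-form on $\Sigma$.

\begin{lemma}\label{ricci}
The factors $\Sigma$ and $G$ are orthogonal for the Ricci tensor of
\eqref{fib}, and
\begin{enumerate}
\item[(i)] along $G$, the Ricci endomorphism equals
$\rho(P)-\mathrm{div}\,L-\gamma(\tr L,L)$,
\item[(ii)] along $\Sigma$, the Ricci tensor equals
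$\Ric_\gamma-\nabla\tr L-\tr(L\otimes L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The projection onto $\Sigma$ is a pseudo-Riemannian submersion with an
integrable horizontal distribution, and $L(X)$ is the shape operator of the
fibres in the normal direction $X$. Assertions (i) and (ii) are O'Neill's
formulas \cite[9.36]{besse} for this case. By the same formulas, $\Ric(X,u)$,
for $u\in\mathfrak g$, is the fibrewise divergence of $L(X)$ evaluated on $u$.
As $G$ is unimodular, this equals $\tr[L(X)\,\mathrm{ad}\,u]$ up to sign. It
vanishes, since $\mathrm{ad}\,u$ is $\lr$-skew-adjoint, while our commutativity
assumption makes $L(X)$ self-adjoint.
\end{proof}

The following mechanism of incompleteness on $\SL$ was found by Guediri and
Lafontaine \cite{guediri-lafontaine}. See also \cite{bromberg-medina}.

\begin{lemma}\label{incom}
Let $G=\SL$. Suppose that, at some point of $\Sigma$, one has $dP=0$, and there
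exists $p\in\mathfrak g$ such that
\begin{equation}\label{nul}
\langle p,p\rangle=\langle p,P^{-1}p\rangle=0,\qquad
p\text{ and }P^{-1}p\text{ are linearly independent.}
\end{equation}
Then \eqref{fib} is incomplete.
\end{lemma}
\begin{proof}
The fibre over that point is totally geodesic. Its geodesics are the curves
whose left-trivialized velocity $w$ satisfies Euler's equation
$P\dot w=[Pw,w]$. Being null, $p$ is nilpotent, and so it is strictly upper
triangular in some basis of $\R^2$. Then $p^\perp$ consists of the upper
triangular traceless matrices. Thus \eqref{nul} gives $[p,P^{-1}p]=cp$ with
$c\ne0$. Consequently, $w(s)=(1-cs)^{-1}P^{-1}p$ solves Euler's equation, and it
is unbounded as $s\to1/c$.
\end{proof}

The geodesic just described is a reparametrized one-parameter subgroup of $G$.
Left translations by this subgroup map it onto itself and multiply the affine
parameter $1-cs$ by constants. They play here the role of \eqref{dil}.

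\section{A periodic solution}\label{ps}
For functions $x_1,x_2,x_3$ of a real variable $t$ we write
\[
a_i=e^{x_i},\qquad D=a_1a_2a_3,\qquad
U=a_1^2+a_2^2+a_3^2-2(a_1a_2+a_2a_3+a_3a_1).
\]
Given a constant $\lambda\ge0$, consider the equations
\begin{gather}
\ddot x_i=(a_j-a_k)^2-a_i^2+\lambda D,\qquad\{i,j,k\}=\{1,2,3\},\label{ode}\\
\dot x_1\dot x_2+\dot x_2\dot x_3+\dot x_3\dot x_1=U+2\lambda D.\label{con}
\end{gather}
They are the diagonal Bianchi IX equations of general relativity
\cite{taub,wald}. As \eqref{ode} gives
$\ddot x_j+\ddot x_k=\partial(U+2\lambda D)/\partial x_i$, a solution of
\eqref{ode} satisfies \eqref{con} for all $t$ if it does so for one $t$.

\begin{theorem}\label{perio}
For some $\lambda>0$, equations \eqref{ode}--\eqref{con} have a periodic
solution such that, at some time $T$, one has $\dot x_1=\dot x_2=\dot x_3=0$,
and $x_1,x_2,x_3$ are pairwise distinct.
\end{theorem}

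The proof takes up the rest of this section. We set
\[
\xi=x_2-x_1,\qquad\eta=x_1+x_2-2x_3,\qquad\theta=\dot D/D,\qquad
H=\theta D^{-1/2},
\]
and $Q_{ij}=2\ell(a_i,a_j)(a_i+a_j-a_k)$, with $\ell$ as in Remark~\ref{inequ}.
Any solution of \eqref{ode}--\eqref{con} satisfies the relations
\begin{equation}\label{rel}
\begin{array}{rl}
\mathrm{i)}&\ddot x_j-\ddot x_i=-Q_{ij}\,(x_j-x_i),\\[2pt]
\mathrm{ii)}&\ddot\eta=-2(a_1-a_2)^2-2a_3(a_1+a_2-2a_3),\\[2pt]
\mathrm{iii)}&\dot\theta=U+3\lambda D\ge3D^{2/3}(\lambda D^{1/3}-1),\\[2pt]
\mathrm{iv)}&\dot H\le D^{1/2}(\lambda-H^2/6).
\end{array}
\end{equation}
The equalities are linear combinations of \eqref{ode}, and the inequality in
(iii) is \eqref{sch}. By \eqref{con},
$\dot\theta=\sum_{i<j}\dot x_i\dot x_j+\lambda D\le\theta^2/3+\lambda D$. This
yields (iv), since $\dot H=(\dot\theta-\theta^2/2)D^{-1/2}$.

The inequality $\eta>0$ means that $a_3<\sqrt{a_1a_2}$. Hence, by
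Remark~\ref{inequ},
\begin{equation}\label{pos}
\ddot\eta<0\quad\text{and}\quad Q_{12}\ge2a_1a_2\ge2D^{2/3}\quad
\text{wherever }\eta>0.
\end{equation}
We say that a solution \emph{expands} at a given time if $\theta>0$ and
$\lambda^3D>1$, and that it \emph{collapses} if $H<-\sqrt{6\lambda}$. By
(\ref{rel}-iii) and (\ref{rel}-iv),
\begin{equation}\label{per}
\text{each of these two conditions, once satisfied, holds at all later times.}
\end{equation}

For parameters $b\ge1$ and $\lambda\ge0$ with $b+2\lambda<4$, take the maximal
solution of \eqref{ode} having, at $t=0$,
\begin{equation}\label{ini}
(a_1,a_2,a_3)=(b,1,1),\quad(\dot x_1,\dot x_2,\dot x_3)=(0,v,-v),\quad
v=\sqrt{b(4-b-2\lambda)}.
\end{equation}
It satisfies \eqref{con}, since $U(0)=b^2-4b$. Furthermore,
\[
\xi(0)=-\log b,\quad\dot\xi(0)=v,\quad\eta(0)=\log b,\quad\dot\eta(0)=3v,\quad
\theta(0)=0.
\]
Let $[0,T)$, with $0<T\le\infty$, be the largest interval on which the solution
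is defined and $\dot\xi,\dot\eta$ are both positive. Thus $\eta>0$ on $(0,T)$.
We call the pair $(b,\lambda)$ \emph{stopping} if $T$ belongs to the domain of
the solution. In that case $\dot\xi(T),\dot\eta(T)\ge0$, and at least one of
them is zero.

\begin{lemma}\label{stopp}
The stopping pairs form a relatively open set, on which $T$ is continuous.
\end{lemma}
\begin{proof}
It suffices to show that any zero of $\dot\eta$ or $\dot\xi$ at $T$ is simple.
For $\dot\eta$ this is \eqref{pos}. By (\ref{rel}-i), $\xi$ is a nonzero
solution of the linear equation $\ddot\xi=-Q_{12}\xi$. If $\dot\xi(T)=0$, we
therefore have $\xi(T)\ne0$, and $\ddot\xi(T)\ne0$ by \eqref{pos}.
\end{proof}

\begin{lemma}\label{escap}
If $\lambda=0$, the solution collapses at all small times $t>0$. If $\lambda>1$,
it expands at all such times. If $(b,\lambda)$ is not stopping, the solution
expands or collapses at some time in $(0,T)$.
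\end{lemma}
\begin{proof}
For $\lambda=0$ we have $\dot\theta(0)=-v^2<0$. For $\lambda>1$ we have
$\lambda^3D(0)>1$, and $\dot\theta(0)>0$ by (\ref{rel}-iii). This proves the
first two claims.

Suppose that the third one fails. Then $\lambda>0$, and $T$ is the right
endpoint of the domain. On $(0,T)$, absence of expansion means that $\dot D\le0$
wherever $\lambda^3D>1$, and absence of collapse means that
$d(D^{-1/2})/dt=-H/2\le\sqrt{6\lambda}/2$. So, with some constant $c>0$,
\begin{equation}\label{bds}
c\,(1+t)^{-2}\le D\le\max(b,\lambda^{-3})\quad\text{on }[0,T).
\end{equation}
Both $\xi$ and $\eta$ are increasing and, by \eqref{pos}, concave wherever they
are positive. If $T$ were finite, $\xi,\eta$ and $\log D$ would thus be bounded
on $[0,T)$. The same would follow for all $x_i$, then for $\ddot x_i$ and
$\dot x_i$, and the solution would extend past $T$.

Hence $T=\infty$. By \eqref{pos} and \eqref{bds}, $t^2Q_{12}\to\infty$ as
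$t\to\infty$. Sturm comparison with the oscillatory equation
$\ddot y=-t^{-2}y$ now shows that $\xi$ has infinitely many positive zeros. This
is impossible, as $\dot\xi>0$.
\end{proof}

\begin{lemma}\label{lefts}
If $(1,\lambda)$ is stopping, then $\dot\eta(T)>0$, and so $\dot\xi(T)=0$.
\end{lemma}
\begin{proof}
Put $y_i=x_i-x_3$ and $W=\dot y_2y_1-y_2\dot y_1$. At $t=0$ we have
$y_1=y_2=0$, $\dot y_1=v$ and $\dot y_2=2v$. On $(0,T]$ both $\xi=y_2-y_1$ and
$\eta=y_2+y_1$ are positive, so that $y_2>0$ and $a_2>a_1$. The latter
inequality gives $\ell(a_2,a_3)>\ell(a_1,a_3)$ and
$a_2+a_3-a_1>|a_1+a_3-a_2|$. Therefore $Q_{23}>Q_{13}$. By (\ref{rel}-i),
\[
\dot W=(Q_{13}-Q_{23})\,y_1y_2.
\]
As long as $y_1$ stays positive, $W$ thus decreases from $0$, and $y_2/y_1$
decreases from $2$. In particular $y_1\ge y_2/2$, which prevents $y_1$ from
having a first zero in $(0,T]$. It follows that $W(T)<0$. Since
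$2W=\dot\xi\eta-\xi\dot\eta$ and $\dot\xi(T)\ge0$, we get $\dot\eta(T)>0$.
\end{proof}

\begin{lemma}\label{right}
There exists $\varepsilon\in(0,1/2)$ such that, for all $\lambda\in[0,5/4]$, the
pair $(4-2\lambda-\varepsilon,\lambda)$ is stopping, with $\dot\xi(T)>0$, and so
$\dot\eta(T)=0$.
\end{lemma}
\begin{proof}
Consider first the data \eqref{ini} with $b=4-2\lambda$, that is, $v=0$. Here
$b\ge3/2$, so that $\xi(0)<0$, $\dot\eta(0)=0$ and $\ddot\eta(0)=-2b(b-1)<0$. By
compactness there is $\delta>0$ such that, for all $\lambda\in[0,5/4]$, the
solution exists on $[0,\delta]$, has $\xi<0$ there, and has
$\dot\eta(\delta)<0$. These properties persist for $b=4-2\lambda-\varepsilon$
with a small $\varepsilon>0$. Then $T<\delta$, while
$\ddot\xi=-Q_{12}\xi>0$ on $(0,T]$ by \eqref{pos}. Hence $\dot\xi(T)>v>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{perio}]
With $\varepsilon$ as in Lemma~\ref{right}, let $K$ be the trapezoid
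\[
0\le\lambda\le5/4,\qquad1\le b\le4-2\lambda-\varepsilon,
\]
the $b$-axis being horizontal. Define four subsets of $K$ by the following
conditions.
\begin{enumerate}
\item[$\mathcal P$:] the solution expands at some time in $(0,T)$, or the pair
is stopping and $\theta(T)>0$.
\item[$\mathcal N$:] the solution collapses at some time in $(0,T)$, or the pair
is stopping and $\theta(T)<0$.
\item[$\mathcal U$:] the pair is stopping and $\dot\xi(T)>0$.
\item[$\mathcal V$:] the pair is stopping and $\dot\eta(T)>0$.
\end{enumerate}
They are relatively open, by Lemma~\ref{stopp} and continuous dependence of
solutions on $(b,\lambda)$. Clearly $\mathcal U\cap\mathcal V=\varnothing$, and
\eqref{per} gives $\mathcal P\cap\mathcal N=\varnothing$. By Lemma~\ref{escap},
the bottom side lies in $\mathcal N$, and the top side in $\mathcal P$. By
Lemmas~\ref{lefts} and~\ref{right}, $\mathcal U$ misses the left side, and
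$\mathcal V$ the right one. Lemma~\ref{squar} thus provides a pair
$(b,\lambda)\in K$ lying in none of the four sets.

According to Lemma~\ref{escap}, this pair is stopping, and $\lambda>0$. At $T$
we have $\theta=\dot\xi=\dot\eta=0$, that is, $\dot x_1=\dot x_2=\dot x_3=0$.
Uniqueness of solutions of \eqref{ode}, applied at $0$ and at $T$, gives
\[
(x_1,x_2,x_3)(-t)=(x_1,x_3,x_2)(t),\qquad x_i(2T-t)=x_i(t).
\]
So the solution is defined on $\R$ and has the period $4T$. If $x_i(T)=x_j(T)$
for some $i\ne j$, then $x_i=x_j$ identically, by (\ref{rel}-i). This is
excluded, since $\dot x_1,\dot x_2,\dot x_3$ are pairwise distinct at $t=0$.
\end{proof}

\section{From periodic solutions to compact quotients}\label{fp}
\begin{lemma}\label{einst}
Given a solution of \eqref{ode}--\eqref{con}, let
$P=\mathrm{diag}(a_1,a_2,a_3)$ in an orthonormal basis of $\mathfrak g$. Then
$\Ric=-2\lambda g$ for the metric
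\begin{equation}\label{fou}
g=\tfrac14D\,dt^2+\langle P\,\cdot\,,\cdot\,\rangle.
\end{equation}
\end{lemma}
\begin{proof}
We use Lemma~\ref{ricci} with $\gamma=\frac14D\,dt^2$. For the unit vector field
$X=2D^{-1/2}\partial_t$ one has $L(X)=D^{-1/2}\mathrm{diag}(\dot x_i)$, and
hence
\[
\mathrm{div}\,L+\gamma(\tr L,L)=2D^{-1}\mathrm{diag}(\ddot x_i).
\]
By \eqref{rhd} and \eqref{ode}, the Ricci endomorphism along $G$ equals
$-2\lambda$. Next, by (\ref{rel}-iii) and \eqref{con},
\[
D\Ric(X,X)=-2\dot\theta+\theta^2-\sum_i\dot x_i^2
=-2(U+3\lambda D)+2(U+2\lambda D)=-2\lambda D.\qedhere
\]
\end{proof}

\begin{theorem}\label{lorfo}
For any cocompact lattice $\Gamma\subseteq\SL$, the four-manifold
$S^1\times(\Gamma\backslash\SL)$ carries an incomplete real-analytic Lorentzian
Einstein metric with $\kappa<0$.
\end{theorem}
\begin{proof}
Take the solution provided by Theorem~\ref{perio}. The equations being symmetric
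in $x_1,x_2,x_3$, we may renumber these so that $a_1<a_3<a_2$ at $T$. In
Lemma~\ref{einst} we use an orthonormal basis $e_1,e_2,e_3$ of
$\mathfrak{sl}(2,\R)$ in which $e_3$ is timelike. The metric \eqref{fou} is then
Lorentzian, Einstein, periodic in $t$, and invariant under left translations. It
therefore descends to $S^1\times(\Gamma\backslash\SL)$.

At $t=T$ we have $dP=0$. Due to our numbering, there exists $\phi\in(0,\pi/2)$
with $a_1^{-1}\cos^2\phi+a_2^{-1}\sin^2\phi=a_3^{-1}$. The vector
$p=(\cos\phi)e_1+(\sin\phi)e_2+e_3$ now satisfies \eqref{nul}, and
incompleteness follows from Lemma~\ref{incom} and Remark~\ref{inher}.
\end{proof}

\section{The remaining signatures}\label{rs}
Taking a product with a circle destroys the Einstein condition when
$\kappa\ne0$, and so dimension five needs its own argument. Nilpotent
perturbations of the Killing form, such as the one below, were used to obtain
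Einstein metrics on simple Lie groups in \cite{derdzinski-gal}.

\begin{theorem}\label{lorfi}
There exists an incomplete compact Lorentzian Einstein manifold of dimension
five, with $\kappa<0$.
\end{theorem}
\begin{proof}
Choose a basis $e_1,e_2,e_3$ of $\mathfrak{sl}(2,\R)$ with
$\langle e_i,e_j\rangle$ equal to $1$ if $i+j=4$ and to $0$ otherwise. The
endomorphism $N$ with $Ne_3=e_2$, $Ne_2=e_1$, $Ne_1=0$ is self-adjoint. Let
$(\Sigma,\gamma_0)$ and $h,k,o$ be as in Theorem~\ref{surfa}. We form the metric
\eqref{fib} with
\[
\gamma=\gamma_0/2,\qquad P=\exp Z,\qquad Z=hN+kN^2.
\]
It is Lorentzian, since $\langle Pu,u\rangle=\langle e^{Z/2}u,e^{Z/2}u\rangle$.
As $L=dZ/2$ is strictly triangular, Lemma~\ref{ricci}(ii) gives $\Ric=-2\gamma$
along $\Sigma$. By \eqref{rho}, $\rho(P)=-2-4Z-10Z^2$. With $\Delta$ denoting
the Laplacian of $\gamma_0$, the Ricci endomorphism along $G$ thus equals
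\[
-2-4Z-10Z^2-\Delta Z=-2-(\Delta h+4h)N-(\Delta k+4k+10h^2)N^2=-2.
\]
So $g$ is Einstein, and it descends to $\Sigma\times(\Gamma\backslash\SL)$.

At $o$ we have $dP=0$ and $h\ne0$. For $r\in\R$, the null vector
$p=-\frac12r^2e_1+re_2+e_3$ satisfies
$\langle p,P^{-1}p\rangle=\frac12h^2-k-2hr$, which vanishes for a suitable $r$.
All eigenvectors of $P$ at $o$ are multiples of $e_1$. Hence \eqref{nul} holds,
and Lemma~\ref{incom} applies.
\end{proof}

We can now answer the question raised in the Introduction.

\begin{theorem}\label{main}
An incomplete compact Einstein manifold of signature $(n_-,n_+)$ exists if and
only if $n_-\ge1$, $n_+\ge1$ and $n_-+n_+\ge4$.
\end{theorem}
\begin{proof}
Put $n=n_-+n_+$. Definite metrics on compact manifolds are complete. If $n\le3$,
an indefinite Einstein metric is, up to sign, Lorentzian of constant curvature,
and such metrics on compact manifolds are complete by \cite{carriere,klingler}.

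For the converse, Remark~\ref{inher} allows us to assume that $n_-\le n_+$. The
case $n_-\ge2$ is Theorem~\ref{rflat}. For $n_-=1$ and $n=4$ or $5$, see
Theorems~\ref{lorfo} and~\ref{lorfi}. If $n_-=1$ and $n\ge6$, we multiply the
manifold of Theorem~\ref{lorfo} by a compact hyperbolic manifold of dimension
$n-4$, which exists by \cite{borel}, rescaled so as to have the same Einstein
constant.
\end{proof}

\renewcommand{\thesection}{\Alph{section}}
\section*{Appendix A: A hyperbolic surface with a prescribed eigenvalue}
\setcounter{section}{1}\setcounter{theorem}{0}\setcounter{equation}{0}
We need a special case of a comparison theorem of Bakry and Qian
\cite{bakry-qian}: for a compact Riemannian domain with smooth convex boundary,
diameter $d$, and Ricci curvature at least $-1$, the first nonzero Neumann
eigenvalue $\mu$ is not less than that of $-u''-xu'$ on $[-d/2,d/2]$. The
substitution $w=e^{x^2/4}u'$ turns the latter problem into the Dirichlet problem
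for $-w''+(x^2/4-1/2)w$. Consequently,
\begin{equation}\label{neu}
\mu\ge\pi^2/d^2-1/2.
\end{equation}

\begin{theorem}\label{surfa}
There exist a closed surface $(\Sigma,\gamma_0)$ of curvature $-1$, smooth
functions $h,k$ on $\Sigma$, and a point $o\in\Sigma$, such that
\[
\Delta h+4h=0,\qquad\Delta k+4k=-10h^2,\qquad h(o)\ne0,\qquad dh_o=dk_o=0.
\]
\end{theorem}
\begin{proof}
Let $F$ be a quadrilateral in the hyperbolic plane with three right angles, and
with the angle $\pi/3$ at the fourth vertex $o$. Denote by $a,b$ the lengths of
the two sides not containing $o$, by $I$ the side of length $a$, and by $b'$ the
length of the side joining $I$ to $o$. Such $F$ exists for every $b>0$, and
\cite[Theorem 2.3.1]{buser}
\[
\sinh a\sinh b=1/2,\qquad\cosh b'=(2/\sqrt3)\cosh b.
\]
In Fermi coordinates along $I$, the metric is $dr^2+\cosh^2r\,dx^2$, and $F$ is
given by $0\le x\le a$ and $0\le r\le R(x)$, where $b\le R(x)\le b'$.

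Let $\nu(b)$ be the least eigenvalue of $-\Delta$ on $F$ with the Dirichlet
condition on $I$ and the Neumann condition on the other sides. It depends
continuously on $b$, and
\[
\frac{\pi^2}{4b'^2\cosh b'}\ \le\ \nu(b)\ \le\ \frac{\pi^2\cosh b}{4b^2}.
\]
The lower bound comes from Wirtinger's inequality on each segment
$x=\mathrm{const}$, and the upper one from the test function
$\sin[\pi\min(r,b)/(2b)]$. If $\sinh b=3/8$, then $\cosh b'<5/4$, that is,
$b'<\log2$, and so $\nu(b)>4.1$. If $\sinh b=4/3$, then $b=\log3$ and
$\cosh b=5/3$, and so $\nu(b)<3.5$. We fix an intermediate $b$ with $\nu(b)=4$.

The diameter $d$ of $F$ is the length of the diagonal through $o$. Since
$3/8\le\sinh b\le4/3$,
\[
\cosh^2d=\cosh^2a\cosh^2b'=\tfrac43\bigl(\tfrac54+\sinh^2a+\sinh^2b\bigr)
\le\tfrac43\bigl(\tfrac54+\tfrac{16}9+\tfrac9{64}\bigr)<4.3.
\]
Hence $d<1.4$, and the right-hand side of \eqref{neu} exceeds $4.5$.

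Reflections in the sides of $F$ generate a discrete group $W$ with the
fundamental domain $F$. As $I$ meets both adjacent sides at right angles, there
is a homomorphism $\chi:W\to\{\pm1\}$ sending the reflection in $I$ to $-1$ and
the other three to $1$. By Selberg's lemma, $\ker\chi$ contains a torsion-free
normal subgroup of $W$ of finite index. Let $\Sigma$ be the quotient of the
plane by this subgroup.

The nonnegative eigenfunction for $\nu(b)$ extends $\chi$-equivariantly to a
weak, and hence smooth, solution $h$ of $\Delta h+4h=0$ on $\Sigma$. Near $o$ it
is nonnegative and superharmonic, so that $h(o)>0$.

The $W$-invariant eigenfunctions on $\Sigma$ restrict to Neumann eigenfunctions
on $F$. Inequality \eqref{neu} holds for their nonzero eigenvalues, as one sees
by using them, minus their mean values, as test functions on smooth convex
domains exhausting $F$. Thus $\Delta+4$ is invertible on $W$-invariant
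functions. Since $h^2$ is $W$-invariant, we obtain a $W$-invariant solution $k$.
Finally, $h$ and $k$ are invariant under the rotation by $2\pi/3$ about $o$,
which gives $dh_o=dk_o=0$.
\end{proof}

\section*{Appendix B: Positive Einstein constant}
\setcounter{section}{2}\setcounter{theorem}{0}\setcounter{equation}{0}
Diagonal Bianchi IX vacuum spacetimes with $\kappa=0$ always recollapse
\cite{lin-wald}. For $\kappa>0$, initially expanding ones of the other Bianchi
types approach the de Sitter metric \cite{wald}. Theorem~\ref{perio} shows that
type IX with $\kappa>0$ allows a solution to oscillate forever.

\begin{theorem}\label{posit}
The manifold $S^1\times S^3$ carries a real-analytic Lorentzian Einstein metric
with $\kappa>0$. Its universal covering is globally hyperbolic, spatially
homogeneous, and periodic in time.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{einst} to the solution of Theorem~\ref{perio}, this time with
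$G=\mathrm{SU}(2)$. As $\lr$ is now negative definite, $-g$ has the sign pattern
$(-+++)$, and its Einstein constant is $2\lambda$. The levels of $t$ in
$\R\times S^3$ are compact, spacelike orbits of $G$, and hence Cauchy
hypersurfaces. Periodicity allows us to replace $\R$ with $\R/4T\Z$.
\end{proof}

\end{document}
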